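\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Universality of local cohomology of regular rings]{Universality of local cohomology modules of regular rings of mixed characteristic}
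\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a finitely generated $\FF_p$-algebra. We determine the $B$-modules of the form $\Hom_R(B,H^i_I(R))$, where $R$ is a regular finitely generated $\ZZ$-algebra that maps onto $B$: they are exactly the recursively presented ones. We also prove that every local cohomology module of a finitely generated module over a complete local ring of characteristic $p$ embeds in a local cohomology module of a regular local ring, with only finitely many new associated primes. As consequences, we characterize the sets of primes of $B$ that occur, we show that Lyubeznik's finiteness properties are undecidable for regular rings, and we obtain an iterated local cohomology module of a regular local ring whose support is not closed.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

All rings in this paper are commutative and Noetherian, and $p$ is a prime number. We write $H^i_I(R)$ for the local cohomology of a ring $R$ with support in an ideal $I$. Given a surjection $R\to B$, we view $\Spec B$ as a closed subset of $\Spec R$. For an $R$-module $H$, the largest submodule of $H$ that is a $B$-module is $\Hom_R(B,H)$, and its associated primes are those of $H$ that lie in $\Spec B$.

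Huneke \cite{Hun} and Lyubeznik \cite{Lyu93} asked whether, for a regular ring $R$,
\begin{itemize}
\item[(1)] $H^i_I(R)$ has finitely many associated primes, and
\item[(2)] $H^i_I(R)$ has finite Bass numbers.
\end{itemize}
Both properties hold for regular local rings that contain a field \cite{HS,Lyu93} or are unramified \cite{Lyu00}; see \cite{BBLSZ,Mur} for global results. N\'u\~nez-Betancourt \cite{NB} recovered the unramified case by studying $A[x_1,\ldots,x_n]$ and $A[[x_1,\ldots,x_n]]$ for $\dim A\leq 1$, and he proposed larger base rings as a route to the ramified case.

Singular rings can violate (1) \cite{Sin,Kat,SS} and (2) \cite{Har}, and Ma recently showed that ramified regular local rings can violate both \cite{Ma}. He uses the $p$-torsion in the local cohomology of Stanley--Reisner ideals \cite{SW,DSZ} to transport known examples on hypersurfaces of characteristic $p$ to regular rings. The local cohomology of such hypersurfaces is still special. For instance, its support is closed \cite{HNB,KZ}, whereas Bhatt and Ma have found normal domains for which this fails \cite{BM}. They ask whether local cohomology has some finiteness property that remains to be formulated.

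Our goal is to determine what regularity does impose on local cohomology along a closed subscheme of characteristic $p$. We show that it imposes nothing. Let $R\to B$ be a surjection and let $M$ be a $B$-module. We say that $H^i_I(R)$ \emph{realizes} $M$ if
\begin{itemize}
\item $\Hom_R(B,H^i_I(R))\cong M$, and
\item only finitely many associated primes of $H^i_I(R)$ lie outside $\Spec B$.
\end{itemize}
In this case, $\Ass_R H^i_I(R)$ is the union of $\Ass_B M$ and a finite set, and the two modules have the same zeroth Bass number at every prime of $B$.

A module over a finitely generated ring is \emph{recursively presented} if it is given by a sequence of generators and a recursively enumerable set of relations. Our first result has the same form as Higman's embedding theorem for groups \cite{Hig}.

\begin{Thm}\label{ThmAffine}
Let $B$ be a finitely generated $\FF_p$-algebra. There is a regular, flat, finitely generated $\ZZ$-algebra $A$, with a surjection $A\to B$, such that the following are equivalent for every $B$-module $M$:
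\begin{itemize}
\item[\rm (a)] $M$ is recursively presented;
\item[\rm (b)] $M$ is realized by $H^i_I(R)$ for some polynomial ring $R=A[x_1,\ldots,x_n]$, some ideal $I\subset R$, and some $i$, where the $x_j$ map to zero in $B$;
\item[\rm (c)] $M\cong\Hom_R(B,H^i_I(N))$ for some finitely generated ring $R$ that maps onto $B$, some finitely generated $R$-module $N$, and some $I$ and $i$.
\end{itemize}
If $B$ is a proper quotient of $\FF_p[t_1,\ldots,t_r]$, one can take $\dim A=r+14$.
\end{Thm}

Over complete local rings, no computability hypothesis is needed.

\begin{Thm}\label{ThmComplete}
Let $B$ be a complete local ring of characteristic $p$. Let $M$ be either
\begin{itemize}
\item[\rm (a)] $H^j_J(N)$, for an ideal $J\subset B$ and a finitely generated $B$-module $N$, or
\item[\rm (b)] $M_1\otimes_{B_1}B$, for a finitely generated subring $B_1\subset B$ and a countably generated $B_1$-module $M_1$.
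\end{itemize}
Then $M$ is realized by a local cohomology module $H^i_I(R)$ of a complete regular local ring $R$ that maps onto $B$.
\end{Thm}

In particular, the characteristic $p$ examples of \cite{BM} occur inside the local cohomology of regular rings. These theorems also tell us which sets of primes appear. The class $\Sigma^0_2$, which contains the recursively enumerable sets and their complements, is recalled in Section \ref{SecAffine}.

\begin{Thm}\label{ThmAss}
Let $\cP$ be a set of prime ideals of a ring $B$ of characteristic $p$.
\begin{itemize}
\item[\rm (a)] Suppose that $B$ is finitely generated. Then $\cP=\Ass_RH^i_I(R)\cap\Spec B$ for some regular finitely generated ring $R$ mapping onto $B$, and some $I$ and $i$, if and only if $\cP$ is a $\Sigma^0_2$ set.
\item[\rm (b)] Suppose that $B$ is complete local with finite residue field, and that $\dim B/P=1$ for all $P\in\cP$. Then $\Ass_RH^i_I(R)$ is the union of $\cP$ and a finite set, for some complete regular local ring $R$ mapping onto $B$ and some $I$ and $i$, if and only if $\cP$ is countable.
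\end{itemize}
\end{Thm}

One might hope to restore finiteness by allowing only mild ramification. This is not possible.

\begin{Thm}\label{ThmMild}
Let $B$ and $M$ be as in Theorem \ref{ThmComplete}. Let $(D,\fm_D)$ be a complete local ring with the same residue field as $B$ and with $p\in\fm_D^2$. There is a complete regular local ring $(R,\fm)$ that maps onto both $B$ and $D$, such that $p\notin\fm^3$, the ring $R/pR$ is a unique factorization domain, and $M$ is a submodule of some $H^i_I(R)$.
\end{Thm}

We deduce that (1) and (2) are undecidable (Corollary \ref{CorUndecidable}), and that $H^0_J(H^i_I(R))$ can have infinitely many minimal primes for a regular local ring $R$ (Corollary \ref{CorSupport}). Our results do not decide whether $H^i_I(R)$ itself has closed support when $R$ is regular.

The proofs have three steps. In Section \ref{SecGraphs}, we attach a module to a labelled graph and show that its reduction modulo $p$ is a local cohomology module, up to adjoining variables. In Section \ref{SecStaudt}, we use graphs to encode linear algebra over a hypersurface that is a union of lines in a family of planes. This is an adaptation of the von Staudt constructions behind the universality theorems of Mn\"ev \cite{Mne} and Vakil \cite{Vak}. In Section \ref{SecRecursive}, we run counter machines in the socle of Hartshorne's example \cite{Har}. Section \ref{SecAffine} combines these steps, passing from a hypersurface $g=0$ to the regular ring $p=g$ as in \cite{Ma}, and proves Theorems \ref{ThmAffine} and \ref{ThmAss}(a). Theorems \ref{ThmComplete} and \ref{ThmAss}(b) are proved in Section \ref{SecComplete}, and Theorem \ref{ThmMild} in Section \ref{SecMild}.

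\section{Graphs and local cohomology}\label{SecGraphs}

Unadorned tensor products are over $\ZZ$. For variables $x=x_1,\ldots,x_n$, let $E_x=H^n_{(x)}(\ZZ[x])$. This is the free abelian group on the monomials whose exponents are all negative. If $H$ is an $A$-module, then $H\otimes E_x$ is an $(x)$-torsion $A[x]$-module, and
\begin{equation}\label{EqSocle}
\Hom_{A[x]}(A,H\otimes E_x)=H,\qquad \Ass_{A[x]}(H\otimes E_x)=\Ass_AH.
\end{equation}

Let $A$ be a regular ring of finite dimension $d$, and let $\cI^0\to\cdots\to\cI^d$ be an injective resolution of $A$. Let $\cV$ be a finite set. Suppose that we are given closed sets $Z_F\subset\Spec A$, for $F\subset\cV$, such that $Z_F\subset Z_{F'}$ whenever $F'\subset F$. We denote by $K(Z)$ the total complex of
$$
\bigoplus_{F\subset\cV}\Gamma_{Z_F}(\cI).
$$
Here $\Gamma_{Z_F}(\cI^q)$ has degree $q-|F|$, and the second differential is the simplicial boundary formed from the inclusions $\Gamma_{Z_F}\subset\Gamma_{Z_{F\setminus\{e\}}}$. The next lemma is a version with coefficients of the formula for local cohomology at monomial ideals (cf. \cite{Mus}).

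\begin{Lemma}\label{LemmaSimplicial}
There are an integer $n$ and an ideal $I\subset R=A[x_1,\ldots,x_n]$ such that $H^{n+j}_I(R)\cong H^j(K(Z))\otimes E_x$ for all $j\geq-3$.
\end{Lemma}

\begin{proof}
For each $e\in\cV$, take a block $x_e$ of $\ell=d+5$ variables, so that $n=\ell|\cV|$. Let $W_F\subset\Spec R$ be the set of primes that lie over $Z_F$ and contain $x_e$ for all $e\notin F$. Let $I$ define $W=\bigcup_FW_F$.

Let $C_e$ be the \v Cech complex of $\ZZ[x_e]$ on the variables $x_e$, in degrees $0,\ldots,\ell$, and let $C'_e$ be its subcomplex in degrees $\geq1$. Set
$$
D_F=\bigotimes_{e\in F}C'_e\otimes\bigotimes_{e\notin F}C_e.
$$
These are bounded complexes of free abelian groups. The cone of $C'_e\to C_e$ is quasi-isomorphic to $C_e/C'_e=\ZZ[x_e]$. Tensoring these cones with each other and with $\cI$, we see that $R$ is quasi-isomorphic to the total complex $Y$ of $\bigoplus_F\cI\otimes D_F$, where the summand for $F$ is shifted down by $|F|$. Consider the subcomplex
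$$
Y'=\bigoplus_F\Gamma_{Z_F}(\cI)\otimes D_F.
$$

We claim that $Y'$ represents $R\Gamma_W(R)$. The cohomology of $\Gamma_{Z_F}(\cI^q)\otimes D_F$ is supported in $W_F$, so $R\Gamma_W(Y')=Y'$. The quotient $Y/Y'$ has a finite filtration with factors $\mathcal J\otimes D_F$, where $\mathcal J$ is an injective $A$-module with $\Gamma_{Z_F}(\mathcal J)=0$. By Mayer--Vietoris, it is enough to show that $R\Gamma_{W_{F'}}$ kills such a factor for every $F'$. If $F\subset F'$, then $W_{F'}$ lies over $Z_F$, and $R\Gamma_{Z_F}(\mathcal J)=0$. Otherwise, pick $e\in F\setminus F'$. Then $W_{F'}\subset V(x_e)$, and every term of $\mathcal J\otimes D_F$ is a direct sum of modules on each of which some variable of $x_e$ is invertible. This proves the claim.

The natural map $D_\emptyset\to E_x[-n]$ restricts to surjections $D_F\to E_x[-n]$, which give an $R$-linear surjection of complexes $Y'\to K(Z)\otimes E_x[-n]$. The cohomology of $C_e$ is $E_{x_e}$ in degree $\ell$. That of $C'_e$ is $E_{x_e}$ in degree $\ell$ and $\ZZ[x_e]$ in degree $1$. By the K\"unneth formula, the kernel of $D_F\to E_x[-n]$ has free cohomology, concentrated in degrees $\leq n-\ell+1$. Hence the kernel of $Y'\to K(Z)\otimes E_x[-n]$ has no cohomology above degree $d+n-\ell+1=n-4$, and the lemma follows.
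\end{proof}

\begin{Def}\label{DefGraph}
A \emph{labelled graph} over a ring $A$ is a finite simple graph with an element $f_e\in A$ for each vertex $e$ and elements $f_\epsilon,k_\epsilon\in A$ for each edge $\epsilon$, such that $f_\epsilon$ divides $f_e$ whenever $e\in\epsilon$. We call $f_e$ and $f_\epsilon$ the \emph{types} of $e$ and $\epsilon$. A vertex of type $0$ is \emph{null}. Orient the edges. The \emph{module} of the graph is the cokernel $G$ of
\begin{equation}\label{EqGraph}
\bigoplus_\epsilon A_{f_\epsilon}\xrightarrow{\ (\partial,\iota)\ }\bigoplus_eA_{f_e}\,e\ \oplus\ \bigoplus_\epsilon A_{f_\epsilon k_\epsilon},
\end{equation}
where $\iota$ is the localization map, and $\partial(\lambda)=\lambda e-\lambda e'$ on the summand of $\epsilon=(e,e')$.
\end{Def}

The formation of $G$ commutes with base change, and null vertices contribute zero summands.

\begin{Prop}\label{PropGraph}
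Let $A$ be a regular ring of finite dimension, and let $G$ be the module of a labelled graph over $A$. There are an integer $n$ and an ideal $I\subset R=A[x_1,\ldots,x_n]$ such that
$$
H^{n-3}_I(R)\cong (G/pG)\otimes E_x\qquad\text{and}\qquad H^i_I(R)=0\ \text{ for } i>n-3.
$$
\end{Prop}

\begin{proof}
Let $\cV$ consist of the vertices and one more point $*$. For a vertex $e$ and an edge $\epsilon=\{e,e'\}$, set
\begin{gather*}
Z_\emptyset=Z_{\{*\}}=Z_{\{e\}}=\Spec A,\qquad Z_{\{e,*\}}=V(f_e),\\
Z_{\{e,e'\}}=V(k_\epsilon),\qquad Z_{\{e,e',*\}}=V(k_\epsilon,f_\epsilon).
\end{gather*}
Let all the other $Z_F$ be empty. Then $K(Z)$ is the cone of the inclusion of $\bigoplus_{*\notin F}\Gamma_{Z_{F\cup\{*\}}}(\cI)$ in $\bigoplus_{*\notin F}\Gamma_{Z_F}(\cI)$, so it is quasi-isomorphic to the quotient. For an injective module $\mathcal J$, the module $\Gamma_{(f)}(\mathcal J)$ is injective and $\mathcal J/\Gamma_{(f)}(\mathcal J)=\mathcal J_f$. The quotient is therefore the total complex of
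$$
\bigoplus_\epsilon\Gamma_{(k_\epsilon)}(\cI)_{f_\epsilon}\xrightarrow{\ \partial\ }\bigoplus_e\cI_{f_e}.
$$
By the same facts, this is a subcomplex of the tensor product of \eqref{EqGraph} with $\cI$ over $A$, with acyclic quotient. Thus $K(Z)$ is quasi-isomorphic to \eqref{EqGraph}, placed in degrees $-2$ and $-1$.

Let $L$ be a triangulation of a disc attached to a circle by a map of degree $p$ (cf. \cite[Example 5.11]{SW}). Its augmented chain complex $\widetilde C(L)$, with a face $F'$ in degree $-|F'|$, is homotopy equivalent to $\ZZ\xrightarrow{p}\ZZ$ in degrees $-3$ and $-2$. Add the vertices of $L$ to $\cV$. Put $Z'_{F\cup F'}=Z_F$ if $F'$ is a face of $L$, possibly empty, and $Z'_{F\cup F'}=\emptyset$ otherwise. Then $K(Z')=K(Z)\otimes\widetilde C(L)$. Its cohomology is $G/pG$ in degree $-3$ and zero in higher degrees. We conclude by Lemma \ref{LemmaSimplicial}.
\end{proof}

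\section{Von Staudt constructions}\label{SecStaudt}

Let $\Omega$ be a regular domain, let $\Sigma\subset\Omega$ be a finite set containing $0$ and $1$, and let $\Omega_0$ be the subring generated by $\Sigma$. Set
\begin{equation}\label{EqG}
g=v\prod_{c\in\Sigma}(u-cv),\qquad S=\Omega[u,v]/(g).
\end{equation}
The linear factors of $g$ are pairwise nonassociate prime elements, and they include $u$, $v$, and $u-v$. Let $\cE$ be the set of primes of $S$ that are minimal over an ideal generated by two different factors. It is a finite set of primes of height one, and it contains $(u,v)S$. We regard $\Omega$-modules as $S$-modules killed by $u$ and $v$.

\begin{Prop}\label{PropStaudt}
Let $f\in\Omega$ be nonzero, let $f_1,\ldots,f_l$ be divisors of $f$, and let $\theta_1,\ldots,\theta_l\in\Omega_0^m$. Set
$$
C=\Omega_f^m\Big/\sum_{\nu=1}^l\Omega_{f_\nu}\theta_\nu.
$$
There is a labelled graph over $S$ whose module $G$ contains $C$ and satisfies $\Ass_S(G/C)\subset\cE$. Its types are among $0,f,f_1,\ldots,f_l$, and each $k_\epsilon$ is a product of factors of $g$.
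\end{Prop}

\begin{proof}
Each edge will have a \emph{color} $h_\epsilon$, which is either a linear factor of $g$ or one of the quadrics
$$
uv,\qquad u(u-v),\qquad v(u-v),
$$
and we take $k_\epsilon=g/h_\epsilon$. Every vertex $e$ that is not null will be joined to three new null vertices by edges of type $f_e$, one of each quadratic color. All other edges will have linear colors. We first describe the module of any such graph.

The kernel of $S\to S_{k_\epsilon}$ is $h_\epsilon S$. We therefore have an exact sequence
\begin{equation}\label{EqGprime}
0\to G'\to G\to\Coker\iota\to0,\qquad G'=\bigoplus_eS_{f_e}e\Big/\sum_{\epsilon=(e,e')}h_\epsilon S_{f_\epsilon}(e-e').
\end{equation}
The module $\Coker(S\to S_{k_\epsilon})$ is an increasing union of submodules with successive quotients $S/(h_\epsilon,k_\epsilon)$. Since $h_\epsilon,k_\epsilon$ is a regular sequence in the regular ring $\Omega[u,v]$, these quotients have no embedded primes. Hence $\Ass\Coker\iota\subset\cE$.

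Let $C'=(u,v)G'$. Then $G'/C'=\bigoplus_e\Omega_{f_e}$, so $\Ass(G/C')\subset\cE$. The three quadrics generate $(u,v)^2$, and $(u,v)S/(u,v)^2S=\Omega u\oplus\Omega v$. It follows that
$$
C'=\bigoplus_e\left(\Omega_{f_e}ue\oplus\Omega_{f_e}ve\right)\Big/\sum_{\epsilon=(e,e')\text{ of linear color}}\Omega_{f_\epsilon}h_\epsilon(e-e').
$$
It remains to choose the vertices and the edges of linear color so that $C'\cong C$.

Call $(ue,ve)\in C'\times C'$ the \emph{position} of the vertex $e$. Null vertices are at $(0,0)$, and we add a new one whenever one is needed. Begin with $m$ vertices of type $f$, each joined to a null vertex by an edge of type $f$ and color $v$. At this stage $C'=\Omega_f^m$, and these vertices are at $(\xi,0)$, where $\xi$ runs over the standard basis.

Fix $\nu$. Suppose that we add a vertex $e$ of type $f_\nu$ and join it to two different existing vertices $e_1,e_2$ by edges of type $f_\nu$, whose colors $h_1,h_2$ form a basis of $\Omega u\oplus\Omega v$. Here $e_1$ and $e_2$ are required to have type $0$, $f$, or $f_\nu$. This move does not change $C'$, because the new relations just identify the new summands $\Omega_{f_\nu}h_je$ with their images $\Omega_{f_\nu}h_je_j$. The position of $e$ is determined by $h_je=h_je_j$.

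Say that $\alpha\in\Omega_f^m$ is \emph{constructible} if such moves can produce a vertex at $(\alpha,0)$. Zero and the standard basis vectors are constructible. Given vertices at $(\alpha,0)$ and $(\beta,0)$, and $c\in\Sigma$, we obtain in turn a vertex
\begin{itemize}
\item at $(\beta,\beta)$, joined by $u$ to $(\beta,0)$ and by $u-v$ to a null vertex;
\item at $(\alpha,\beta)$, joined by $u$ to $(\alpha,0)$ and by $v$ to $(\beta,\beta)$;
\item at $(\alpha-c\beta,0)$, joined by $u-cv$ to $(\alpha,\beta)$ and by $v$ to a null vertex.
\end{itemize}
Thus the constructible elements form an $\Omega_0$-module, which contains $\theta_\nu$.

Construct a vertex at $(\theta_\nu,0)$ for every $\nu$. Then join it to a null vertex by an edge of type $f_\nu$ and color $u$. These last edges replace $\Omega_f^m$ by its quotient $C$.
\end{proof}

\section{Recursively presented modules}\label{SecRecursive}

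In this section, $T_0=\FF_p[X_1,\ldots,X_r]$ and $F$ is the free $T_0$-module with a basis indexed by $\NN$. We fix a computable bijection $n\mapsto\mu_n$ from $\NN$ to $F$. A $T_0$-module is recursively presented exactly when it is isomorphic to $F/N$ for a submodule $N$ such that $\{n:\mu_n\in N\}$ is recursively enumerable.

A \emph{counter machine} has finitely many states and finitely many counters with values in $\NN$. Every state $q$, except for the halting state, carries one instruction of one of two kinds:
\begin{itemize}
\item[(i)] add $1$ to counter $j$ and pass to state $q'$;
\item[(ii)] if counter $j$ is positive, subtract $1$ from it and pass to $q'$; otherwise, pass to $q''$.
\end{itemize}
Let $\phi:\NN\to\NN$ be a total computable function. By Minsky's theorem \cite[Chapter 14]{Min}, some machine with two counters transforms $(2^n,0)$ into $(2^{\phi(n)},0)$ for all $n$. With a third counter, one can pass from $n$ to $2^n$ and back. Hence some machine with three counters, started at $(n,0,0)$, halts at $(\phi(n),0,0)$. Writing instructions as relations is a standard device in combinatorial algebra (cf. \cite{KS}). We need it in the following form, where $s=s_1,s_2,s_3$ are variables and $s_J=\{s_j:j\in J\}$.

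\begin{Lemma}\label{LemmaMachine}
Let $M_0$ be a recursively presented $T_0$-module. There are a finite set $Q$, finitely many vectors $\psi_\nu\in T_0[s]^Q$, and subsets $J_\nu\subset\{1,2,3\}$ such that
$$
T_0[s]^Q\Big/\sum_\nu T_0[s_{J_\nu}]\,\psi_\nu
$$
is the direct sum of $M_0$ and a free $T_0$-module.
\end{Lemma}

\begin{proof}
Write $M_0=F/N$. Choose a computable bijection $(\pi_1,\pi_2):\NN\to\NN^2$ and a computable function $\rho$ such that $N=\{\mu_{\rho(n)}:n\in\NN\}$. Define computable functions $\sigma$ and $\chi_i$ by $\mu_{\sigma(n)}=\mu_{\pi_1(n)}+\mu_{\pi_2(n)}$ and $\mu_{\chi_i(n)}=X_i\mu_n$. Then $M_0$ has generators $e_n$, standing for $\mu_n$, and defining relations
$$
e_{\sigma(n)}=e_{\pi_1(n)}+e_{\pi_2(n)},\qquad e_{\chi_i(n)}=X_ie_n,\qquad e_{\rho(n)}=0\qquad(n\in\NN).
$$
Indeed, these relations say that $\mu_n\mapsto e_n$ is $T_0$-linear and kills $N$. They form finitely many families $\sum_\phi c_\phi e_{\phi(n)}=0$, where $c_\phi\in T_0$ and $\phi$ runs over a finite set of total computable functions.

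For each such $\phi$, take a machine with three counters that computes it, with initial state $q_\phi$. Let $Q$ be the disjoint union of the sets of states, with all halting states identified to one state $q_\infty$. The $T_0$-basis $s_1^{n_1}s_2^{n_2}s_3^{n_3}q$ of $T_0[s]^Q$ is the set of configurations. For an instruction of kind (i), factor out $T_0[s](q-s_jq')$. For an instruction of kind (ii), factor out
$$
T_0[s](s_jq-q')\qquad\text{and}\qquad T_0[s_{\{1,2,3\}\setminus\{j\}}](q-q'').
$$
This identifies every configuration with its successor, so the quotient is free on the resulting equivalence classes. Successors are unique, so two configurations are equivalent only if their forward orbits meet. The classes $e_n$ of the halting configurations $s_1^nq_\infty$ are therefore distinct, and the class of $s_1^nq_\phi$ is $e_{\phi(n)}$. Finally, for each family of relations, factor out $T_0[s_1]\sum_\phi c_\phi q_\phi$. This imposes the defining relations of $M_0$ on the $e_n$ and does not involve the other classes.
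\end{proof}

Let $y$ denote the twelve variables $a_j,b_j,a'_j,b'_j$, for $j=1,2,3$, and let $f=a_1b_1a_2b_2a_3b_3$.

\begin{Prop}\label{PropRecursive}
Let $M_0$ be a recursively presented $T_0$-module, regarded as a $T_0[y]$-module killed by $y$. There are finitely many monomials $f_\nu$ dividing $f$, and vectors $\theta_\nu\in T_0[y]^m$, such that
$$
C_0=T_0[y]_f^m\Big/\sum_\nu T_0[y]_{f_\nu}\theta_\nu
$$
is $(y)$-torsion, contains $M_0$, and has $C_0/M_0$ free over $T_0$.
\end{Prop}

\begin{proof}
Let $\cH=H^6_{(a,b)}(T_0[a,b,s])$. It is the free $T_0[s]$-module on the monomials in $a_1,b_1,\ldots,a_3,b_3$ whose exponents are all negative. We make it a $T_0[y]$-module by letting $a'_j$ and $b'_j$ act as $a_js_j$ and $b_js_j$. This is a tensor product of three copies of Hartshorne's module \cite{Har}. It is $(y)$-torsion, and the submodule killed by $y$ is $T_0[s]f^{-1}$. Since $s_j=a'_j/a_j=b'_j/b_j$, the natural map $T_0[y]_f\to\cH$ is surjective, with kernel
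\begin{equation}\label{EqKernel}
\sum_{j=1}^3\left(T_0[y]_{f/a_j}+T_0[y]_{f/b_j}+T_0[y]_f\,(a_jb'_j-a'_jb_j)\right).
\end{equation}

For $J\subset\{1,2,3\}$, let $f_J=\prod_{j\in J}a_jb_j$, and let $\cH_J\subset\cH$ be the image of $T_0[y]_{f_J}f^{-1}$. It is spanned over $T_0$ by the monomials whose factor in $a_j,b_j,s_j$ equals $(a_jb_j)^{-1}$ for every $j\notin J$. The submodule of $\cH_J$ killed by $y$ is thus $T_0[s_J]f^{-1}$.

With the notation of Lemma \ref{LemmaMachine}, define $T_0[y]$-linear maps
$$
\alpha:\bigoplus_\nu\cH_{J_\nu}\to\bigoplus_\nu\cH^{12},\qquad\beta:\bigoplus_\nu\cH_{J_\nu}\to\cH^Q,
$$
where $\alpha$ multiplies each component by the twelve variables $y$, and $\beta((\xi_\nu))=\sum_\nu\xi_\nu\psi_\nu$. Let $C_0=\Coker(\alpha,\beta)$. It is $(y)$-torsion, and there is an exact sequence
$$
0\to\cH^Q/\beta(\Ker\alpha)\to C_0\to\Coker\alpha\to0.
$$
We have $\beta(\Ker\alpha)=\sum_\nu T_0[s_{J_\nu}]\psi_\nu f^{-1}$. So the first term contains the module of Lemma \ref{LemmaMachine}, with the $T_0$-free quotient $(\cH/T_0[s]f^{-1})^Q$. The last term is $T_0$-free because $\alpha$ is extended from an $\FF_p$-linear map. Hence $M_0\subset C_0$, and $C_0/M_0$ is free.

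By \eqref{EqKernel} and the definition of $\cH_J$, the module $C_0$ has a presentation of the required form, except that the vectors $\theta_\nu$ lie in $T_0[y]_f^m$. Multiplication by a large power of $f$ is an automorphism of $T_0[y]^m_f$ that clears their denominators.
\end{proof}

\section{Local cohomology of regular rings of finite type}\label{SecAffine}

We state the construction in a form that also applies to complete rings. Let $\Lambda$ be a polynomial ring over $\ZZ$, or a power series ring over a complete discrete valuation ring $V$ with uniformizer $p$. Let $T=\Lambda/p\Lambda$. Fix $t_1,\ldots,t_r\in\Lambda$, and map $T_0\to T$ by $X_i\mapsto t_i$.

Let $\Sigma\subset\Lambda[y]$ consist of $0$, $1$, the twelve variables $y$, and the $t_i$, where a $t_i$ is omitted if it repeats an earlier element modulo $p$. Define $g$ by \eqref{EqG}, and set
$$
A=\Lambda[y,u,v]/(p-g),\qquad\fn=(y,u,v)A.
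$$
Then $A/\fn=T$, and $A/pA$ is the ring $S$ of Section \ref{SecStaudt} for $\Omega=T[y]$. We view $\cE$ as a subset of $\Spec A$. No prime in $\cE$ contains $\fn$, because $\fn S$ has height $13$.

\begin{Lemma}\label{LemmaRegular}
The ring $A$ is regular, of finite dimension, and flat over $\ZZ$.
\end{Lemma}

\begin{proof}
Every prime number is either a unit of $\Lambda[y,u,v]$ or a prime element that does not divide $p-g$. This gives flatness. Let $(O,\mathfrak q)$ be the localization of $\Lambda[y,u,v]$ at a prime containing $p-g$. We must show that $p-g\notin\mathfrak q^2$.

If $p\notin\mathfrak q$, then all factors of $g$ are units, and so is $\partial(p-g)/\partial a_1=vg/(u-a_1v)$. Suppose that $p\in\mathfrak q$. Then $g\in\mathfrak q$, and $p\notin\mathfrak q^2$ because $O/pO$ is regular. If two factors of $g$ lie in $\mathfrak q$, then $g\in\mathfrak q^2$ and we are done. If only one does, then $O/(p,g)$ is a localization of $\Omega[u]$ or $\Omega[v]$. It is then regular, so $g\notin\mathfrak q^2+pO$.
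\end{proof}

\begin{Prop}\label{PropMain}
Let $M_0$ be a recursively presented $T_0$-module, and let $M=M_0\otimes_{T_0}T$. There are an $A$-module $G\supset M$ and an ideal $I\subset R=A[x_1,\ldots,x_n]$ such that
$$
H^{n-3}_I(R)\cong G\otimes E_x\qquad\text{and}\qquad\Ass_A(G/M)\subset\cE\cup\{\fn\}.
$$
\end{Prop}

\begin{proof}
Take $C_0$ from Proposition \ref{PropRecursive}, and let $C=C_0\otimes_{T_0}T$. Since $C_0/M_0$ is free over $T_0$, we have $M\subset C$, and $C/M$ is free over $T$. As $C/M$ is also $(y)$-torsion, its only possible associated prime is $\fn$.

The image of $T_0[y]$ in $\Omega$ is generated by the image of $\Sigma$, so Proposition \ref{PropStaudt} applies to $C$. It gives a labelled graph over $S$ with module $G\supset C$ and $\Ass(G/C)\subset\cE$. The labels are zero, monomials in $y$, and products of factors of $g$. The same expressions define a labelled graph over $A$, whose module reduces to $G$ modulo $p$. The result follows from Lemma \ref{LemmaRegular} and Proposition \ref{PropGraph}.
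\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAffine}]
Write $B=T/\fb$, with $T=\FF_p[t_1,\ldots,t_r]$ and $\fb\neq0$. Take $\Lambda=\ZZ[t_1,\ldots,t_r]$, so that $T_0=T$. The ring $A$ above has dimension $r+14$ and maps onto $B$.

Assume (a). Then $M$ is recursively presented over $T$, and we take $G$ and $I$ from Proposition \ref{PropMain}. The finite set $\cE\cup\{\fn\}$ does not meet $\Spec B$. Hence $\Hom_A(B,G/M)=0$, and so $\Hom_A(B,G)=M$. Moreover, $\Ass G\subset\Ass M\cup\cE\cup\{\fn\}$. By \eqref{EqSocle}, the module $H^{n-3}_I(R)$ realizes $M$. This proves (b), which clearly implies (c).

Assume (c). The elements of a \v Cech complex that computes $H^i_I(N)$ are given by finite expressions. Since $R$ and $N$ are finitely presented, the valid equalities between such expressions are recursively enumerable. So are the cocycles and the coboundaries. We can therefore enumerate the cocycles $\zeta_0,\zeta_1,\ldots$ whose products with the generators of $\Ker(R\to B)$ are coboundaries. They generate $M$. The relations among them are the finite combinations $\sum r_n\zeta_n$ that are coboundaries, and these are recursively enumerable too. This proves (a).
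\end{proof}

We code the ideals of a finitely generated $\FF_p$-algebra by finite lists $c$ of generators. A set of primes is $\Sigma^0_2$ if the set of all its codes has the form
\begin{equation}\label{EqSigma}
\{c:\ (c,j)\notin W\text{ for some }j\in\NN\},
\end{equation}
with $W$ recursively enumerable. Equivalently, the set of codes is defined by a decidable condition preceded by quantifiers $\exists\,\forall$.

\begin{proof}[Proof of Theorem \ref{ThmAss}(a)]
If the codes of $\cP$ are given by \eqref{EqSigma}, let $M=\bigoplus_{(c,j)\notin W}B/(c)$. This module is recursively presented: take a generator killed by $c$ for every pair $(c,j)$, and set it equal to zero when $(c,j)$ appears in $W$. Since $\Ass M=\cP$, Theorem \ref{ThmAffine} gives $R$, $I$, and $i$.

Conversely, by Theorem \ref{ThmAffine}, a set $\Ass_RH^i_I(R)\cap\Spec B$ equals $\Ass M$ for a recursively presented $M$. A list $c$ codes one of its members if and only if $(c)$ is prime and there is $\xi\in M$ such that $(c)\xi=0$ and every $b$ with $b\xi=0$ lies in $(c)$. Ideal membership in $B$ is decidable, and vanishing in $M$ is recursively enumerable. So this condition has the form $\exists\,\forall$.
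\end{proof}

\begin{Cor}\label{CorUndecidable}
There are a regular finitely generated $\ZZ$-algebra $R$ and a module $H=H^i_I(R)$ for which none of the following questions about a maximal ideal $P\subset R$ can be decided by an algorithm:
\begin{itemize}
\item whether $P$ is an associated prime of $H$;
\item whether $H_P$ has finitely many associated primes;
\item whether the zeroth Bass number of $H$ at $P$ is finite.
\end{itemize}
\end{Cor}

\begin{proof}
Let $B=\FF_p[t_1,t_2,t_3]$. List effectively the monic irreducible polynomials $\pi_0,\pi_1,\ldots$ of $\FF_p[t_3]$, and let $P_e=(t_1,t_2,\pi_e)$. Choose a recursively enumerable set $W\subset\NN$ that is not recursive. The module
$$
M=\bigoplus_{e\notin W}\ \bigoplus_{l\geq1}\left(B/P_e\oplus B/(t_1-t_2^l,\pi_e)\right)
$$
is recursively presented, so it is realized by some $H$. At $P=P_e$, the answer to each question determines whether $e\in W$.
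\end{proof}

\section{Local cohomology of complete regular rings}\label{SecComplete}

\subsection{Countably generated modules}
A single power series can record an arbitrary set of relations. This allows us to remove the hypothesis of recursive presentation.

\begin{Lemma}\label{LemmaOracle}
Let $T$ be a $T_0$-algebra, let $M_0$ be a countably generated $T_0$-module, and let $M=M_0\otimes_{T_0}T$. There are a recursively presented $T_0[\tau,Y]$-module $U_0$ and a series $\phi\in\FF_p[[\tau]]$ with the following property. The base change $U$ of $U_0$ to $T[[\tau]]$ along $Y\mapsto\phi$ contains $M$ as a submodule killed by $\tau$, and $U/M$ is a direct sum of modules $T[[\tau]]/(\tau^j)$.
\end{Lemma}

\begin{proof}
With the notation of Section \ref{SecRecursive}, write $M_0=F/N$, and let $\phi=\sum_{\mu_n\in N}\tau^n$. The generators of $U_0$ are the basis of $F$, together with one element $\gamma_\pi$ for each monic polynomial $\pi\in\FF_p[\tau]$. The relations are
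$$
\tau F=0,\qquad\tau^{n+1}\gamma_\pi=0,\qquad(Y-\pi)\gamma_\pi=\mu_n,\qquad\text{where } n=\deg\pi.
$$
This presentation is recursive, and it does not depend on $N$.

Now put $Y=\phi$. If $\pi\equiv\phi$ modulo $\tau^{n+1}$, the relations for $\pi$ become $\tau^{n+1}\gamma_\pi=0$ and $\mu_n=0$. Such a $\pi$ of degree $n$ exists exactly when $\mu_n\in N$. So these generators and relations, together with $F$, define the direct sum of $M$ and of modules $T[[\tau]]/(\tau^{n+1})$.

For any other $\pi$, we have $\phi-\pi=\eta\tau^j$, with $\eta$ a unit and $j\leq n$. The relation $\tau^j\gamma_\pi=\eta^{-1}\mu_n$ then implies $\tau^{n+1}\gamma_\pi=0$. Since $\tau^j$ is a nonzerodivisor of $T[[\tau]]$, adjoining $\gamma_\pi$ with this single relation kills no existing element, and it contributes a summand $T[[\tau]]/(\tau^j)$ to the quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmComplete}]
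Write $B=T/\fb$, where $T=k[[z]]$ is a power series ring in finitely many variables and $\fb\neq0$. We claim that $M$ is contained in a $T$-module $M'=M_0\otimes_{T_0}T$, for some $T_0\to T$ and some countably generated $M_0$, such that $M'/M$ is torsion-free.

In case (b), map the variables of $T_0$ to lifts of generators of $B_1$ and to generators of $\fb$. Then $M_0=M_1$ gives $M'=M$. In case (a), let $K$ be the tensor product over $T$ of a finite free resolution of $N$ and the \v Cech complex on lifts of generators of $J$. Then $M=H^j(K)$. Let $M'=\Coker(K^{j-1}\to K^j)$, so that $M'/M\subset K^{j+1}$. Only finitely many elements of $T$ occur as denominators and matrix entries in $K^{j-1}\to K^j$. Hence $M'$ has the required form, and the claim is proved.

Take $U\supset M'$ from Lemma \ref{LemmaOracle}. Let $V$ be a Cohen ring of $k$, and apply Proposition \ref{PropMain} to $U_0$ with $\Lambda=V[[z,\tau]]$. We obtain $A$-modules $M\subset M'\subset U\subset G$ and an ideal $I\subset A[x]$ such that
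$$
H^{n-3}_I(A[x])\cong G\otimes E_x,\qquad\Ass_A(G/M)\subset\cE\cup\{\fn,\ \fn+\tau A\}.
$$
Map $A[x]$ onto $B$ by killing $\fn$, $\tau$, $x$, and $\fb$. The finite set above does not meet $\Spec B$. As in the proof of Theorem \ref{ThmAffine}, the module $H=H^{n-3}_I(A[x])$ realizes $M$.

Let $R$ be the completion of $A[x]$ at the closed point of $\Spec B$. It is a complete regular local ring, flat over $A[x]$, and $B\otimes_{A[x]}R=B$. Therefore $H^{n-3}_{IR}(R)=H\otimes_{A[x]}R$ and $\Hom_R(B,H^{n-3}_{IR}(R))=M$. By \cite[Theorem 23.2]{Mat}, the associated primes of $H^{n-3}_{IR}(R)$ are those of the rings $R/PR$, for $P\in\Ass H$. The primes $P\in\Spec B$ contribute only themselves, and there are finitely many other $P$. Thus $H^{n-3}_{IR}(R)$ realizes $M$.
\end{proof}

\begin{Ex}\label{ExCurves}
Let $B=k[[t_1,t_2]]$, where $k$ is a field of characteristic $p$, and let $P_l=(t_1-t_2^l)$ for $l\geq1$. Choose any sequence $m_l\in\NN\cup\{\aleph_0\}$. Theorem \ref{ThmComplete} applies to $\bigoplus_l(B/P_l)^{\oplus m_l}$. It gives a local cohomology module of a complete regular local ring whose zeroth Bass number at $P_l$ is $m_l$ for every $l$.
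\end{Ex}

\begin{Cor}\label{CorSupport}
For every $p$, there are a complete regular local ring $R$ of residue characteristic $p$, ideals $I,J\subset R$, and an integer $i$, such that $H^0_J(H^i_I(R))$ has infinitely many minimal primes. In particular, its support is not closed.
\end{Cor}

\begin{proof}
Take $m_l=1$ in Example \ref{ExCurves}, and let $J=\Ker(R\to B)$. The associated primes of $H^0_J(H^i_I(R))$ are exactly the $P_l$, which are pairwise incomparable.
\end{proof}

\subsection{Countable sets of primes}
The primes in Theorem \ref{ThmAss}(b) are generated by arbitrary power series. We show that, up to radical, they can all be defined over one finitely generated subring.

\begin{Lemma}\label{LemmaInterpolation}
Let $(B,\fm)$ be a complete local ring, let $B_0\subset B$ be a dense subring, and let $P_1,P_2,\ldots$ be distinct primes with $\dim B/P_n=1$. There are elements $\Phi\in B$ and $b_n\in B_0$ such that $\Phi-b_n\in P_l$ if and only if $l=n$.
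\end{Lemma}

\begin{proof}
Let $\Phi_0=0$ and $\mathfrak a_n=\fm^nP_1\cdots P_{n-1}$. Suppose that $\Phi_{n-1}$ and $b_1,\ldots,b_{n-1}$ have been chosen. The ideal $\mathfrak a_n+P_n$ is $\fm$-primary, so the coset $\Phi_{n-1}+\mathfrak a_n+P_n$ is open. The finitely many sets $b_l+P_l$ and $b_l+P_n$, for $l<n$, are closed and have empty interior. Choose $b_n\in B_0$ in the open coset and outside these sets. Then choose $\Phi_n\in\Phi_{n-1}+\mathfrak a_n$ with $\Phi_n-b_n\in P_n$.

The limit $\Phi$ of the $\Phi_n$ satisfies $\Phi\equiv\Phi_l\equiv b_l$ modulo $P_l$. For $n\neq l$, we get $\Phi-b_n\equiv b_l-b_n\not\equiv0$ modulo $P_l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmAss}(b)]
The module $H^i_I(R)$ is countably generated, so it has countably many associated primes. Conversely, let $\cP$ be countable. Since the residue field is finite, $B$ has a dense finitely generated subring $B_0$.

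Start with the ideals $\fc_P=0$, for $P\in\cP$. We enlarge them in rounds, keeping $\fc_P\subset P$. For every $P$, and every minimal prime $P'\neq P$ of $\fc_P$, choose a prime $P''\neq P$ of dimension one that contains $P'$. This is possible because $P'$ is not maximal, and a prime of dimension at least two lies in infinitely many primes of dimension one. Apply Lemma \ref{LemmaInterpolation} to the countable set formed by $\cP$ and all the $P''$, and add $\Phi-b_P$ to $\fc_P$. This element lies in $P$ and in no other minimal prime of the old $\fc_P$. So every minimal prime of the new $\fc_P$, other than $P$, strictly contains one of the old primes $P'$.

After $\dim B$ rounds, $\fc_P$ has radical $P$ for every $P\in\cP$. All the $\fc_P$ are extended from the subring generated by $B_0$ and the finitely many elements $\Phi$. Theorem \ref{ThmComplete}(b) applies to $M=\bigoplus_PB/\fc_P$, and $\cP\subset\Ass M\subset\cP\cup\{\fm\}$.
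\end{proof}

\section{Mild ramification}\label{SecMild}

The rings constructed so far have a reducible special fiber. We now add a quadratic form to $g$ and check that the embedding of $M$ survives.

\begin{proof}[Proof of Theorem \ref{ThmMild}]
We keep $\Lambda$, $\Omega$, $g$, and the labelled graph from the proof of Theorem \ref{ThmComplete}. Let $\Pi=\Omega[u,v]$, and let $\overline G$ be the module of the graph with the same labels over $\Pi$. Then $G=\overline G/g\overline G$, and $M$ lies in the submodule $G'$ of \eqref{EqGprime}.

Choose generators $d_1,\ldots,d_m$ of $\fm_D$, with $m\geq3$, and write $p=\sum d_jd'_j$, with $d'_j\in\fm_D$. Take new variables $w_j,w'_j$, and set
$$
q=\sum_{j=1}^mw_jw'_j,\qquad A'=\Lambda[[y,u,v,w,w']]/(p-g-q).
$$
This is a regular local ring, and $A'/pA'$ is a completion of $S'=\Pi[w,w']/(g+q)$. Apply Proposition \ref{PropGraph} to the same graph over $A'$, obtaining $I\subset A'[x]$. Since $H^i_I(A'[x])=0$ for $i>n-3$ and $H^m_{(w)}$ is right exact, we have
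\begin{align*}
H^{n-3+m}_{I+(w)}(A'[x])&\cong H^m_{(w)}\left(H^{n-3}_I(A'[x])\right)\\
&\cong\left(\overline G\otimes_\Pi H^m_{(w)}(A'/pA')\right)\otimes E_x.
\end{align*}
Let $R=A'[[x]]$, which maps onto $B$ with $w$ and $w'$ going to zero. Completion is flat and does not change the $B$-module $M$. So, to embed $M$ in $H^{n-3+m}_{(I+(w))R}(R)$, it is enough to embed it $S'$-linearly in $\overline G\otimes_\Pi H^m_{(w)}(S')$.

Grade $S'$ by $\ZZ^m$, with $\Pi$ in degree zero and $\deg w_j=-\deg w'_j$ the $j$-th basis vector. The module $H^m_{(w)}(S')$ is the cokernel of $g+q$ on $\Pi[w']\otimes E_w$. Let $\omega=(w_1\cdots w_m)^{-1}$. The component of degree $\deg\omega$ is $(\Pi/g\Pi)\omega$, and it is killed by every $w_j$. The component of degree $\deg(w'_j\omega)$ has generators $\omega/w_j$ and $w'_j\omega$, with relations
$$
g\,\omega/w_j+w'_j\omega=0,\qquad g\,w'_j\omega=0.
$$
It is thus $\Pi/g^2\Pi$. Hence $G$ is a graded component of $\overline G\otimes_\Pi H^m_{(w)}(S')$, on which $w_j$ acts as zero and $w'_j$ acts as
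$$
-g:\ \overline G/g\overline G\to\overline G/g^2\overline G.
$$

We claim that this map kills $G'$. Let $e$ be a vertex that is not null, let $\lambda\in\Pi_{f_e}$, and let $h_1,h_2,h_3$ be the quadratic colors. The edge of color $h_l$ from $e$ to a null vertex makes $\lambda e$ divisible in $\overline G$ by every power of $g/h_l$. So $h_l^2\lambda e\in g^2\overline G$. Since $g$ has degree at least $15$ in $u$ and $v$,
$$
g\in(u,v)^8=(h_1,h_2,h_3)^4\subset(h_1^2,h_2^2,h_3^2).
$$
Therefore $g\lambda e\in g^2\overline G$, which proves the claim and gives the embedding.

It remains to check the properties of $R$. The variables $z,\tau,y,u,v,w,w',x$ form a regular system of parameters, and $p=g+q$, so $p\notin\fm^3$. The hypersurface $R/pR$ is regular outside $V(w,w')$, which has codimension at least $2m-1\geq5$. A local complete intersection that is regular in codimension at most three is factorial \cite[Expos\'e XI, Corollaire 3.14]{SGA}. Finally, a coefficient map $V\to D$ extends to a surjection $R\to D$ that sends $w_j$ to $d_j$, $w'_j$ to $d'_j$, and all other variables to zero.
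\end{proof}

\begin{Cor}
Let $(D,\fm_D,k)$ be a complete local ring of residue characteristic $p$. The following are equivalent:
\begin{itemize}
\item[\rm (a)] $p\notin\fm_D^2$;
\item[\rm (b)] property {\rm(1)} holds for every regular local ring that maps onto $D$;
\item[\rm (c)] property {\rm(2)} holds for every regular local ring that maps onto $D$.
\end{itemize}
\end{Cor}

\begin{proof}
Under (a), every such regular local ring is unramified, so (b) and (c) follow from \cite[Theorem 1]{Lyu00}. If $p\in\fm_D^2$, apply Theorem \ref{ThmMild} to $B=k[[t_1,t_2]]$ and $M=\bigoplus_{l\geq1}\left(k\oplus B/(t_1-t_2^l)\right)$. The resulting module $H^i_I(R)$ has infinitely many associated primes and an infinite dimensional socle.
\end{proof}

\end{document}
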